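\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\dlt}{\delta}
\newcommand{\lmb}{\lambda}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calP}{\mathcal P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hlap}{\triangle_{\mathrm H}}

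\begin{document}

\title[Loss of energy at the first singular time]{Loss of energy at the first singular time \\ for the Euler equations on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth, bounded solution of the unforced incompressible Euler equations on a closed Riemannian manifold which loses kinetic energy at its first singular time. The manifold is a torus of high dimension with a smooth metric arbitrarily close to the flat one, and the fraction of the energy that is lost is arbitrarily close to one. By weak-strong uniqueness, no weak solution with the same smooth initial datum conserves energy.

The solution is exact and explicit, and convex integration is not used. It is driven by a self-replicating mechanism of the kind proposed by Tao, and it mixes one of its own components in finite time.
\end{abstract}
\maketitle

\section{Introduction}
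Let $(M,g)$ be a closed smooth Riemannian manifold. We consider the \emph{incompressible Euler equations}
\begin{equation} \label{eq:euler} \tag{E}
\left\{
\begin{aligned}
\rd_t u + \nb_u u &= -\nb p, \\
\dv u &= 0,
\end{aligned}
\right.
\end{equation}
whose smooth solutions conserve the kinetic energy $\calE(t) = \frac12 \nrm{u(t)}_{L^2(M)}^2$. Onsager \cite{Ons} proposed that an ideal fluid can nevertheless dissipate, by sending its energy to infinitely small scales in finite time. In this paper we show that, on a suitable manifold, this happens to the solution of \eqref{eq:euler} issued from a smooth initial datum.

Most of the work on Onsager's proposal concerns the regularity threshold $1/3$. Energy is conserved above it, by Constantin-E-Titi \cite{CET} and Cheskidov-Constantin-Friedlander-Shvydkoy \cite{CCFS} on flat spaces and by Isett-Oh \cite{IO} on closed manifolds. Below it, convex integration produces solutions which do not conserve energy (Isett \cite{Is}), which dissipate it \cite{BDSV}, and which do so locally \cite{GKN}. These solutions are highly non-unique, and the loss of energy is put in by the construction. They do not show that the equations ever \emph{require} dissipation. For the Navier-Stokes equations, anomalous dissipation has been obtained with forces that act on small scales; see Bru\`e-De~Lellis \cite{BD} and Cheskidov-Peng \cite{CP}.

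For a smooth datum there is no freedom of choice up to the first singular time $T$. The solution has a weak limit $u(T)$, and one may ask whether $\calE(T) = \calE(0)$. This question was studied by Shvydkoy \cite{Sh}, Leslie-Shvydkoy \cite{LS} and Chae-Wolf \cite{CW}, who restricted the possible failure of the equality under additional hypotheses. Singularities are now known to form from smooth data: with a smooth force by Alp\"oge-Buckmaster \cite{AB}, following a program of C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and without a force by OpenAI \cite{OAI} and Alp\"oge-Buckmaster-Coiculescu \cite{ABC} (see also \cite{Zh}). To our knowledge, no loss of energy is known for any of these solutions. For a bounded velocity, such a loss requires oscillations of order one on a set of positive measure, all arriving at the same instant.

We work in the setting proposed by Tao \cite{T1,T2}, in which the manifold may be chosen freely. Tao suggested that the Euler dynamics might be flexible enough to contain a machine that builds smaller and faster copies of itself \cite{T0,T2}. Finite-dimensional systems were embedded in this spirit in \cite{T1,TdL,CMP}. We construct such a machine, using the following ideas.
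\begin{enumerate}
\item By a Kaluza-Klein reduction, which extends the warped products of \cite{T2}, each particle can be given a Lagrangian that is polynomial in its own displacement. Displacements in auxiliary directions then serve as \emph{registers}. They can be made to follow any polynomial differential equation by means of Ma\~n\'e's Lagrangian $\frac12 \abs{\dot y - G}^2$ \cite{Ma}.
\item An incompressible fluid on a circle moves rigidly. We use this to give all particles access to finitely many arbitrary smooth functions of time, which we call \emph{signals}. The signals can extract, one at a time, infinitely many very small functions stored in the metric.
\item A register with a large gradient amplifies a very small seed exponentially. Amplification of each layer by its predecessor is the principle of \cite{CM}. We use an exact amplifier: a rotation of three-spheres whose pressure does not depend on the direction of rotation, much as in Brenier's example in the disc \cite{Br}. That direction may therefore oscillate at any frequency in the other variables. The amplified oscillation is copied into a second register, which drives the next amplifier.
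\item Since the system is Hamiltonian, the fluid acts back on the registers and the signals. We cancel this reaction exactly, by subtracting the Lagrangian of a model of the motion and by running each rotation twice with opposite pressures.
\end{enumerate}
Each generation of the machine also applies a shear to two further coordinates. These alternating shears mix a passive component of the velocity, which carries most of the energy. Passive components and alternating shears are familiar tools; see \cite{DM,DEIJ,BD}.

\subsection{Statement of the main results}
We include viscosity in the notion of solution, with $\Hlap$ denoting the Hodge Laplacian.

\begin{definition} \label{def:weak}
Let $\nu \geq 0$. A divergence-free vector field $u$ that is weakly continuous from $[0,T]$ to $L^2(M)$ is a \emph{weak solution with viscosity $\nu$} if
\begin{equation} \label{eq:weak}
\langle u(t), \varphi(t) \rangle - \langle u(0), \varphi(0) \rangle = \int_0^t \langle u, \rd_t \varphi + \nb_u \varphi + \nu \Hlap \varphi \rangle \, \ud t'
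\end{equation}
for all $t \in [0,T]$ and all smooth divergence-free $\varphi$. It is \emph{admissible} if $\calE(t) \leq \calE(0)$ for all $t$. When $\nu = 0$ we speak of a weak solution of \eqref{eq:euler}.
\end{definition}

\begin{theorem}[Loss of energy, short form] \label{thm:short}
There exist a closed smooth Riemannian manifold $M$ and a bounded smooth solution of \eqref{eq:euler} on $[0,1) \times M$ whose weak limit as $t \to 1$ has strictly smaller energy than the initial datum.
\end{theorem}

This is contained in the following more precise statement.

\begin{theorem}[Loss of energy, full form] \label{thm:main}
There is a dimension $d$ with the following property. For every $\eps > 0$, every $C^\infty$ neighborhood of the flat metric on $\bbT^d$ contains a metric $g$ for which \eqref{eq:euler} has a bounded weak solution $u$ on $[0,2] \times \bbT^d$, with bounded pressure $p$, such that:
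\begin{enumerate}
\item $(u,p)$ is smooth on $[0,1) \times \bbT^d$.
\item $\calE(t) = \calE(0) > 0$ for $0 \leq t < 1$, while $\calE(t) = \calE(1) \leq \eps \calE(0)$ for $1 \leq t \leq 2$.
\item The local energy inequality $\rd_t \frac{\abs{u}^2}{2} + \dv \big( (\frac{\abs{u}^2}{2} + p) u \big) \leq 0$ holds in the sense of distributions.
\end{enumerate}
\end{theorem}

The loss is determined by the initial datum, and it is seen by every vanishing viscosity limit.

\begin{corollary} \label{cor:forced}
Let $g$ and $u$ be as in Theorem \ref{thm:main}. For $\nu \geq 0$, let $u^\nu$ be any admissible weak solution on $[0,1]$ with viscosity $\nu$ and $u^\nu(0) = u(0)$.
\begin{enumerate}
\item We have $u^0 = u$ on $[0,1]$. In particular, no weak solution of \eqref{eq:euler} with the smooth datum $u(0)$ has constant energy on $[0,1]$.
\item As $\nu \to 0$, $u^\nu(1) \rightharpoonup u(1)$ in $L^2$. Hence, for every heat-time $s > 0$,
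\begin{equation*}
\lim_{\nu \to 0} \nrm{e^{s \Hlap} u^\nu(1)}_{L^2}^2 \leq \eps \nrm{u(0)}_{L^2}^2.
\end{equation*}
\end{enumerate}
\end{corollary}

\begin{remark}
In the terminology of \cite{LS}, the energy equality fails by oscillation. Theorem \ref{thm:short} also gives a proof of Tao's blow-up conjecture \cite[Conjecture 1.1]{T2} that is independent of \cite{OAI,ABC}.
\end{remark}

\begin{remark}
Several things are not proved here. The dimension is very large and the metric is designed together with the solution, so the flat case and dimension three remain open. We claim neither stability of the solution nor Onsager-critical regularity. Finally, Corollary \ref{cor:forced} shows that almost all the energy of $u^\nu(1)$ has left every fixed scale, but not that viscosity has already destroyed it.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:abstract} contains an abstract theorem, which turns a controlled flow on $\bbT^8$ satisfying certain identities into an unforced Euler flow on a larger torus. The controlled flow is constructed in Section \ref{sec:flow}, and the identities are verified in Section \ref{sec:verify}. In Section \ref{sec:mixing} we show that the flow mixes, and we prove Theorem \ref{thm:main}. Corollary \ref{cor:forced} is proved in Appendix \ref{sec:ws}.

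\subsection{Notations and conventions}
\begin{itemize}
\item We write $\bbT = \bbR / 2\pi \bbZ$. Integrals and $L^2$ norms on tori are taken with respect to the Haar probability measure.
\item A dot denotes the time derivative at a fixed particle label. Displacements are lifted to $\bbR$ by continuity in time.
\item The letter $C$ denotes an absolute constant. Constants $C_m$ may depend on $m$ and on the integer $n_0$ of Section \ref{sec:flow}, but not on the indices $j$ and $n$.
\end{itemize}

\section{Abstract theorem on controlled flows} \label{sec:abstract}
The particles of a controlled flow have labels $(x,z,s) \in \bbT^6 \times \bbT^2 \times \bbT$. At time $t$, such a particle is at the point $(x + \xi, Z, s+t)$ and carries a vector $y$ of registers.

\begin{definition} \label{def:program}
A \emph{program} consists of the following objects, each with finitely many components:
\begin{itemize}
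\item \emph{signals} $b \in C^\infty([0,2])$, with $b(0) = 0$ and $b = 0$ on $[1,2]$;
\item a \emph{library} $\Phi \in C^\infty(\bbT^9)$;
\item maps $\xi(t,x,z) \in \bbR^6$, $Z(t,x,z) \in \bbT^2$ and $y(t,x,z,s)$, continuous for $0 \leq t \leq 2$ and smooth for $t<1$;
\item a function $P(t,x)$, smooth for $t < 1$, with $P$ and $\nb P$ bounded;
\item polynomials $G$, $H$ that vanish when $b = 0$, and a polynomial $\Lambda(b,\xi,y,\dot y)$ that is affine in $\dot y$.
\end{itemize}
They are required to satisfy the following conditions.
\begin{enumerate}
\item For $t<1$, the map $X(t) = (x+\xi,Z)$ is a volume-preserving diffeomorphism of $\bbT^8$. Moreover $X(0) = \mathrm{id}$ and $\abs{\xi} \leq 1$.
\item For $t \neq 1$ we have $\dot y = G(b,\xi,y,\Phi(X,s+t))$ and $\dot Z = H(b,\xi,y)$.
\item For $t \neq 1$ we have, along every trajectory,
\begin{equation} \label{eq:EL}
\ddot \xi + \nb P(t,x+\xi) = \rd_\xi \Lambda, \qquad \frac{\ud}{\ud t} \rd_{\dot y} \Lambda = \rd_y \Lambda, \qquad \rd_b \Lambda = 0.
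\end{equation}
\item We have $\xi = 0$ and $P = 0$ for $t \geq 1$, and $\dot \xi \to 0$ uniformly as $t \to 1$. The functions $y(0)$ and $y(1)$ depend only on $x$.
\end{enumerate}
\end{definition}

The last identity in \eqref{eq:EL} says that the fluid exerts no force on the source of the signals.

\begin{theorem} \label{thm:abstract}
Given a program, there is a torus $M' = \bbT^8 \times \bbT^{N}$ with the following property. Every $C^\infty$ neighborhood of the flat metric on $M'$ contains a metric, with the flat volume form, for which \eqref{eq:euler} has a bounded weak solution $u'$ on $[0,2]$ with bounded pressure, such that:
\begin{enumerate}
\item $u'$ and its pressure are smooth for $t<1$, and the local energy equality holds on $(0,2) \times M'$. The energy of $u'$ is constant on $[0,2]$.
\item The projection of $u'$ to $\bbT^8$ is the velocity field of $X$ for $t<1$, and is zero for $t \geq 1$.
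\end{enumerate}
The number $N$ depends only on the numbers of components and the degrees of the polynomials in the program.
\end{theorem}

We need two lemmas. The first is the Kaluza-Klein reduction.

\begin{lemma} \label{lem:KK}
Let $A_1, \ldots, A_m$ be smooth $1$-forms and $V_1, \ldots, V_m$ smooth functions on a flat torus with coordinates $q$. Add circle coordinates $\vartheta_0, \ldots, \vartheta_m$, and set
\begin{equation} \label{eq:metric}
g = \abs{\ud q}^2 + \sum_{i=1}^m (\ud \vartheta_i + A_i)^2 + \Big( \ud \vartheta_0 - \sum_{i=1}^m V_i (\ud \vartheta_i + A_i) \Big)^2.
\end{equation}
Then $g$ has the flat volume form. Suppose that, for some constants $k_i$, the curve $q(t)$ solves the Euler-Lagrange equations of
\begin{equation} \label{eq:finiteRank}
\tfrac12 \abs{\dot q}^2 + \sum_{i=1}^m k_i \big( A_i(q) \cdot \dot q - V_i(q) \big) - p(t,q).
\end{equation}
Define $\gamma = (q,\vartheta)$ by $\dot \vartheta_i = k_i + V_i - A_i \cdot \dot q$ and $\dot \vartheta_0 = 1 + \sum_i V_i (k_i + V_i)$. Then $\nb_t \dot \gamma = - \nb \tilde p$, where $\tilde p = p - \frac12 \sum_i V_i^2$.
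\end{lemma}
\begin{proof}
The orthonormal coframe in \eqref{eq:metric} is a unipotent transform of the flat one, which gives the first claim. Let $\varpi$ and $k_0, \ldots, k_m$ be the momenta conjugate to $q$ and $\vartheta$. Motion in the potential $\tilde p$ has the Hamiltonian
\begin{equation*}
\tfrac12 \Big\vert \varpi - \sum_i k_i A_i \Big\vert^2 + \tfrac12 \sum_i (k_i + k_0 V_i)^2 + \tfrac12 k_0^2 + \tilde p.
\end{equation*}
The momenta $k_i$ are conserved. For $k_0 = 1$ this Hamiltonian is the Legendre transform of \eqref{eq:finiteRank}, up to a constant, and Hamilton's equations for $\vartheta$ are the stated ones.
\end{proof}

The second lemma produces the signals.

\begin{lemma} \label{lem:ring}
Let $b \in C^\infty([0,2])$ satisfy $b(0) = b(2) = 0$ and $\abs{\dot b} \leq \frac12$. Then there are smooth functions $k$ and $V$ on $\bbT$ and $p$ on $[0,2] \times \bbT$ such that, for every $a \in \bbT$, the curve $q = a + t + b(t)$ satisfies $\ddot q = - k(a) V'(q) - \rd_q p(t,q)$.
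\end{lemma}
\begin{proof}
The map $S(t) = t + b(t)$ is a diffeomorphism of $[0,2]$. Hence $\ddot b(t) = \Psi(S(t))$ for some $\Psi \in C^\infty(\bbT)$, which we may choose with mean zero. Define $k$ and $V$ by the Fourier coefficients
\begin{equation*}
\hat k(l) = \abs{\hat \Psi(l)}^{1/2}, \qquad \widehat{V'}(l) = - \hat \Psi(l) \abs{\hat \Psi(l)}^{-1/2},
\end{equation*}
the latter being zero if $\hat \Psi(l) = 0$. These functions are smooth and real, and $\Psi(S) = - \int_\bbT k(q-S) V'(q) \, \ud q$. Therefore $-k(q - S(t)) V'(q) - \Psi(S(t))$ has mean zero in $q$, and we let $p$ be its primitive with mean zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Multiplying $b$ and $y$ by small constants and adjusting the polynomials, we may assume that $\abs{\dot b} \leq \frac12$ and $\abs{y} \leq 1$. Consider the flat torus with coordinates $q = (q_x,q_z,q_s,q_y,q_b)$, in which there is one circle for each register and each signal. The particle with label $a = (x,z,s,a_y,a_b)$ is given the trajectory
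\begin{equation} \label{eq:traj}
(q_x,q_z) = X(t), \qquad q_s = s+t, \qquad q_y = a_y + y(t) - y(0), \qquad q_{b_i} = a_{b_i} + t + b_i(t).
\end{equation}
Conversely, we use
\begin{equation} \label{eq:subst}
\xi = q_x - x, \qquad y = y(0,x) + (q_y - a_y), \qquad b_i = (q_{b_i} - a_{b_i}) - (q_s - s)
\end{equation}
to regard $\xi$, $y$, $b$ as functions of $a$ and $q$, and we evaluate $\Phi$ at $(q_x,q_z,q_s)$. Let $k^{(i)}, V^{(i)}, p^{(i)}$ be given by Lemma \ref{lem:ring} for $b_i$. Define the time-independent Lagrangian
\begin{equation*}
\mathcal L_a = \tfrac12 \big( \abs{\dot q_x}^2 + \dot q_s^2 + \abs{\dot q_b}^2 + \abs{\dot q_z - H}^2 + \abs{\dot q_y - G}^2 \big) + \Lambda(b,\xi,y,\dot q_y) - \sum_i k^{(i)}(a_{b_i}) V^{(i)}(q_{b_i})
\end{equation*}
and the pressure $p = P(t,q_x) + \sum_i p^{(i)}(t,q_{b_i})$.

For $t \neq 1$, the trajectory \eqref{eq:traj} solves the Euler-Lagrange equations of $\mathcal L_a - p$. Indeed, the two squares containing $G$ and $H$ vanish to second order along it, so they contribute nothing. The equations for $q_x$ and $q_y$ are then the first two identities in \eqref{eq:EL}, and the equation for $q_z$ is trivial. By the third identity, $\Lambda$ does not contribute to the equations for $q_s$ and $q_b$. These reduce to $\ddot q_s = 0$ and to Lemma \ref{lem:ring}.

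Next we bring $\mathcal L_a$ to the form \eqref{eq:finiteRank}. Each displacement in \eqref{eq:subst} is at most $2$ in absolute value. Take a partition of unity $\{\chi_l\}$ on $\bbT$ subordinate to arcs of length $1$, and functions $\phi_l \in C^\infty(\bbT)$ with $\phi_l' = 1$ within distance $5/2$ of $\supp \chi_l$. For $q, a \in \bbT$ with $\abs{q - a} < 5/2$ we have
\begin{equation*}
q - a = \sum_l \chi_l(a) \big( \phi_l(q) - \phi_l(a) \big).
\end{equation*}
Thus, near the trajectory, $\xi$, $y$, $b$ and $\Phi$ are finite sums of products of a smooth function of $a$ and a smooth function of $q$. The same holds for any polynomial in them. Since $\mathcal L_a - \frac12 \abs{\dot q}^2$ is affine in $\dot q$, the Lagrangian $\mathcal L_a - p$ has the form \eqref{eq:finiteRank} near the trajectory, with smooth functions $k_i = k_i(a)$. These do not depend on $z$. Replacing $(k_i,A_i,V_i)$ by $(k_i/\mu, \mu A_i, \mu V_i)$ with $\mu$ small makes the metric \eqref{eq:metric} as close to flat as we wish.

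Lemma \ref{lem:KK} now gives maps $\gamma(t) : M' \to M'$, with $\gamma(0) = \mathrm{id}$, whose trajectories satisfy $\nb_t \dot \gamma = - \nb \tilde p$ for $t \neq 1$. The velocity $\dot \gamma$ is bounded, and it is continuous at $t = 1$ because $\dot \xi$, $G$ and $H$ tend to zero there. The map $X(t)$ preserves measure for all $t$, since for $t \geq 1$ it is a uniform limit of such maps. The map $\gamma(t)$ is obtained from $X(t)$ by successive translations of the remaining coordinates, so it preserves measure as well. For $t<1$ it is a diffeomorphism.

We claim that $\dot \gamma = u'(t,\gamma)$ for a vector field $u'$. This is clear for $t<1$. For $t \geq 1$ the velocity $\dot q$ is the same for all particles. Moreover, every label in $a$ other than $z$ can be recovered from $q$ by \eqref{eq:traj}, because $\xi = 0$ and $y(t) - y(0)$ depends only on $x$. Hence the $k_i(a)$, and with them $\dot \vartheta$, are functions of position.

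Finally, differentiate $\varphi(\gamma)$, $g(\dot \gamma, \psi(\gamma))$ and $\frac12 \abs{\dot \gamma}^2 \varphi(\gamma)$ in time, for test functions $\varphi$ and test vector fields $\psi$, and integrate over the labels. This gives incompressibility, the momentum equation and the energy equalities for $(u',\tilde p)$.
\end{proof}

\section{Construction of the controlled flow} \label{sec:flow}

\subsection{Parameters and potentials}
Fix a large integer $n_0$ and set
\begin{equation*}
\lmb_n = 2^{(n+n_0)!}, \qquad r_n = \lmb_n^{-2} \qquad (n \geq 1).
\end{equation*}
Choose $\sigma_n \in C^\infty(\bbT)$ with $\sigma_n'' = 1$ outside a closed arc $K_n$ of length $2^{-n-n_0}$, such that $\nrm{\sigma_n}_{C^1} \leq C$ and $\nrm{\sigma_n}_{C^m} \leq C_m 2^{nm}$. Put
\begin{equation*}
\bar \sigma_n(\tau) = \sum_{\substack{1 \leq i \leq n \\ i \equiv n \ (2)}} \lmb_i^{-3/2} \sigma_i(\lmb_i \tau), \qquad h_n = \sum_{\substack{1 \leq i \leq n \\ i \equiv n \ (2)}} \lmb_i^{1/2} \in [\lmb_n^{1/2}, \lmb_n].
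\end{equation*}
Define nested open sets $U_n \subset \bbT$ by $U_1 = \{ \lmb_1 \tau \notin K_1, \ \bar \sigma_1' \neq 0 \}$ and
\begin{equation*}
U_{n+1} = \big\{ \tau : \operatorname{dist}(\tau, \bbT \setminus U_n) > 20 r_n, \ \ \lmb_{n+1} \tau \notin K_{n+1}, \ \ \bar \sigma_{n+1}'(\tau) \neq 0 \big\}.
\end{equation*}
On $U_n$ we have $\bar \sigma_n'' = h_n$. The last condition in the definition therefore removes at most one point from each component of the set defined by the others. By induction $U_n$ has at most $4 \lmb_n$ components, so $\abs{U_n \setminus U_{n+1}} \leq C \lmb_n r_n + 2^{-n-n_0}$. Hence
\begin{equation} \label{eq:cantor}
\mathcal C := \bigcap_n U_n^6 \quad \hbox{satisfies} \quad \abs{\bbT^6 \setminus \mathcal C} \leq C 2^{-n_0}.
\end{equation}

Let $\chi_1 = 1$. Let $\chi_{n+1} \in C^\infty(\bbT^6)$ equal $1$ on $U_{n+1}^6$, vanish unless every coordinate is at distance at least $10 r_n$ from $\bbT \setminus U_n$, and satisfy $\nrm{\chi_{n+1}}_{C^m} \leq C_m r_n^{-m}$. Define $P_{-1} = P_0 = 0$ and
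\begin{equation} \label{eq:Pn}
P_n(x) = P_{n-2}(x) + \lmb_n^{-3/2} \chi_n(x) \sum_{i=1}^6 \sigma_n(\lmb_n x_i).
\end{equation}
The sequences $P_{2n}$ and $P_{2n+1}$ converge in $C^1$. On $U_n^6$ we have $P_n = \sum_i \bar \sigma_n(x_i)$, so that $\nb^2 P_n = h_n I$ there.

\subsection{Stages and tasks}
There will be two $\bbR^6$-valued registers $\rho^0, \rho^1$, whose initial values are $0$ and $\nb P_1(x)$. We read the superscripts of $\rho$ and the subscripts of $z$ and $Z$ modulo $2$. The interval $[0,1)$ will be divided into consecutive \emph{stages} $n = 1, 2, \ldots$. Throughout stage $n$ we will have $\rho^n = \nb P_n(x)$, and the net effect of the stage will be
\begin{equation} \label{eq:stage}
\rho^{n+1} \mapsto \rho^{n+1} + \nb (P_{n+1} - P_{n-1})(x), \qquad Z_n \mapsto Z_n + \lmb_{n+1}^{-1/2} \chi_{n+1}(x) \sin (\lmb_{n+2} Z_{n+1}).
\end{equation}
Within stage $n$ we abbreviate
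\begin{equation*}
r = r_n, \qquad h = h_n, \qquad \dlt = \lmb_{n+1}^{-1/20}, \qquad \Gamma = \lmb_n^{1/8}, \qquad \dlt_* = e^{-\Gamma/2}.
\end{equation*}

Take a partition of unity on $\bbT^6$, with $C^m$ norms at most $C_m r^{-m}$, subordinate to balls $B(x_0,r)$ centered on a grid of mesh comparable to $r$. Keep only the balls that meet $\supp \chi_{n+1}$. Divide them into an absolute number of classes, so that the centers in each class are more than $14 r$ apart. By \eqref{eq:Pn}, the operation \eqref{eq:stage} is then the sum of an absolute number $K$ of \emph{tasks}, each of the following form:
\begin{quote}
add $\dlt^{10} \phi(x) w$ to a \emph{target}, which is either $Z_n$ or one component of $\rho^{n+1}$.
\end{quote}
Here $\phi$ is supported in the balls of a single class, and $\nrm{\phi}_{C^m} \leq \lmb_n^{C_m}$. The function $w$ satisfies $\abs{w} \leq \frac12$ and $\nrm{w}_{C^m} \leq \lmb_{n+2}^{C_m}$. It depends on one variable only. This variable is $Z_{n+1}$ if the target is $Z_n$, and is some coordinate $x_i$ otherwise. In the former case we put $i = 1$ for definiteness.

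We perform one task in each \emph{slot} $I_j = [1 - 2^{1-j}, 1 - 2^{-j}]$, $j \geq 1$. Thus stage $n$ consists of the slots with $K(n-1) < j \leq Kn$. Each slot is divided into six equal parts. The first is used for \emph{loading} and the last for \emph{unloading}. The third and the fourth are the \emph{runs} $I_j^+$ and $I_j^-$, and the fluid in $\bbT^8$ moves only during these.

\subsection{The amplifier}
Fix a slot and its task. For each ball of the relevant class we choose a family of three-spheres on which both $P_n$ and $w$ are constant.

\begin{lemma} \label{lem:axis}
For each such ball $B(x_0,r)$ there are a point $o$ with $\abs{o - x_0} = 2r$ and a four-dimensional subspace $E \subset \bbR^6$ which contains $x_0 - o$ and is orthogonal to both $\nb P_n(o)$ and the $i$-th coordinate direction.
\end{lemma}
\begin{proof}
The cube of half-width $9r$ about $x_0$ lies in $U_n^6$. On it, $\nb P_n(x) = h(x - x_*)$ for some $x_* \in \bbR^6$. Since $\bar \sigma_n'$ has no zero in $U_n$, every coordinate of $x_0 - x_*$ has modulus at least $9r$. Let $E'$ be the hyperplane orthogonal to the $i$-th direction, and let $\mathbf n$ be the projection of $x_0 - x_*$ to $E'$. As $\abs{\mathbf n} > 2r$, there is $\mathbf d \in E'$ with $\abs{\mathbf d} = 2r$ and $\mathbf d \cdot (\mathbf n + \mathbf d) = 0$. Take $o = x_0 + \mathbf d$ and $E = E' \cap (\mathbf n + \mathbf d)^\perp$.
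\end{proof}

The balls $B(o,5r)$ are pairwise disjoint and lie in $U_n^6$. On each of them we make the following definitions, and we extend $\alpha$, $\theta$, $J_0 \theta$ and $J_1 \theta$ by zero.
\begin{itemize}
\item $\alpha$ is a cutoff at scale $r$, radial about $o$, with $0 \leq \alpha \leq 1$. It equals $1$ on $B(o,3r)$ and is supported in $B(o,4r)$.
\item $\theta(x)$ is the orthogonal projection of $x - o$ to $E$, multiplied by a cutoff at scale $r$ that equals $1$ on $B(o,4r)$ and is supported in $B(o,5r)$.
\item $J_0$ and $J_1$ are anticommuting orthogonal complex structures on $E$, and $J = \sqrt{1-w^2} \, J_0 + w J_1$.
\end{itemize}
Then $J$ is also an orthogonal complex structure. The vectors $\theta$, $J_0 \theta$, $J_1 \theta$ are mutually orthogonal and have the same length. On $\supp \phi$ we have $\alpha = 1$ and $\abs{\theta} \geq r$.

We now define two functions of time. Fix $\zeta, \psi, \psi_1 \in C_c^\infty(-1,1)$ as follows. The function $\zeta$ is odd, with $\abs{\zeta} \leq 1$ and $\zeta = 1$ on $[\frac14,\frac34]$. The functions $\psi$ and $\psi_1$ are even, with disjoint supports in $\{ \frac14 < \abs{\tau} < \frac34 \}$. We require that $0 \leq \psi \leq 1$, that $\psi = 1$ on some interval, and that $\int \psi_1 = \int (\zeta')^2$. Let $t^\pm$ be the midpoint of $I_j^\pm$ and $4 \ell$ its length. On $I_j^\pm$, evaluating all profiles at $\tau = (t - t^\pm)/\ell$, set
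\begin{equation*}
c = \dlt^4 \zeta \, e^{\Gamma (\psi - 1)}, \qquad \omega = \pm \ell^{-2} \big( \psi_1 - \Gamma \psi'' - \Gamma^2 (\psi')^2 \big).
\end{equation*}
Both functions are zero outside the runs. On each run, $c$ is odd and $\omega$ is even about the midpoint. On the first run we have
\begin{equation} \label{eq:seed}
\ddot c + \omega c = \dlt^4 e^{-\Gamma} \ell^{-2} (\zeta'' + \psi_1 \zeta), \qquad \int_{I_j^+} (\ddot c + \omega c) \, c \, \ud t = 0.
\end{equation}
The first identity expresses the amplification: a force of size $e^{-\Gamma} \dlt^4$ produces a motion of size $\dlt^4$. The second follows from the choice of $\int \psi_1$.

Put $\kappa = \sqrt{1 - c^2 \alpha^2}$, and define the \emph{model displacement} $\xi_0$ and the displacement $\xi$ by
\begin{equation} \label{eq:xi}
\xi_0 = (\kappa - 1) \theta + c \, \alpha J_0 \theta, \qquad
\xi = \begin{cases} (\kappa - 1) \theta + c \, \alpha J \theta & \hbox{on } I_j^+, \\ \xi_0 & \hbox{on the rest of } I_j. \end{cases}
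\end{equation}
The map $x \mapsto x + \xi$ rotates each of the three-spheres that are parallel to $E$ and centered on $o + E^\perp$, because $\alpha$ and $w$ are constant on these spheres. It is therefore a volume-preserving diffeomorphism. By Lemma \ref{lem:axis} we have $\nb P_n(x) \cdot \xi = h \theta \cdot \xi$, and hence
\begin{equation} \label{eq:sphere}
\nb P_n(x+\xi) = \nb P_n(x) + h \xi, \qquad \abs{\xi}^2 = \abs{\xi_0}^2 = 2(1-\kappa) \abs{\theta}^2, \qquad \nb P_n(x) \cdot \xi = - \tfrac{h}{2} \abs{\xi_0}^2.
\end{equation}
We take as pressure $P(t,x) = h^{-1} \omega(t) P_n(x)$.

To carry out the task, let
\begin{equation} \label{eq:write}
D = \dlt \, \phi \, \frac{J_1 \theta}{\abs{\theta}^2}, \qquad \frac{\ud}{\ud t} (\hbox{target}) = \frac{\dlt^9 c}{\int_{I_j^+} c^2 \, \ud t} \, D \cdot \xi \quad \hbox{on } I_j^+.
\end{equation}
The target is constant during the rest of the slot, and all other components of $\rho^0$, $\rho^1$, $Z$ are constant during the whole slot. Since $D \cdot \xi = \dlt \phi c w$ on $I_j^+$, the target increases by exactly $\dlt^{10} \phi w$. This proves \eqref{eq:stage}.

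When the target is $Z_n$, neither its increment nor $\xi$ depends on $Z_n$. In all cases, therefore, $X(t) = (x+\xi,Z)$ is a volume-preserving diffeomorphism of $\bbT^8$ for $t<1$. For $t \geq 1$ we set $\xi = 0$ and $P = 0$, and we keep $Z$, $\rho^0$, $\rho^1$ at their limits as $t \to 1$.

\section{Verification of the program identities} \label{sec:verify}
This section is devoted to the proof of the following statement.

\begin{proposition} \label{prop:program}
The maps $\xi$, $Z$, $P$ of Section \ref{sec:flow} are part of a program. The numbers of components and the degrees of the polynomials in this program do not depend on $n_0$.
\end{proposition}

Put $d_j = e^{-j^2}$. A sequence of functions $W_j$, indexed by the slots, is \emph{negligible} if $d_j^{-k} \nrm{W_j}_{C^m} \to 0$ for all $k$ and $m$. A sum of functions $b_j \in C_c^\infty(\operatorname{int} I_j)$ is a signal whenever $\nrm{b_j}_{C^m} \to 0$ for all $m$. Since $j \leq Kn$, the numbers
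\begin{equation} \label{eq:negl}
\lmb_n^{-1/8}, \qquad \dlt \lmb_n^k, \qquad \dlt_* \lmb_{n+2}^k
\end{equation}
form negligible sequences for each fixed $k$. From the definitions,
\begin{equation} \label{eq:bounds}
\begin{gathered}
\nrm{(\alpha, \theta, J_0 \theta, D/\dlt)}_{C^m} \leq \lmb_n^{C_m}, \qquad \nrm{J \theta}_{C^m} \leq \lmb_{n+2}^{C_m}, \\
\nrm{c}_{C^m} \leq \dlt^4 \lmb_n^{C_m}, \qquad \nrm{\omega}_{C^m} \leq \lmb_n^{1/4} e^{C_m j}, \qquad \int_{I_j^+} c^2 \, \ud t \geq C^{-1} \dlt^8 2^{-j}.
\end{gathered}
\end{equation}

\subsection{Reading from the library}
The next lemma allows us to place any negligible sequence in a register and to remove it again.

\begin{lemma} \label{lem:library}
Let $W_j \in C^\infty(\bbT^8)$ be negligible. Suppose that $W_j$ does not depend on $z_n$ when the target in slot $j$ is $Z_n$. Then there is a register $Y$ which vanishes at the endpoints of each slot and which, during the middle four parts of $I_j$, is constant and equal to the value of $W_j(X)$ at the beginning of $I_j$. Together with two complex auxiliary registers, which also vanish at the endpoints of each slot, it obeys equations of the form in Definition \ref{def:program}(2).
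\end{lemma}
\begin{proof}
Let $N_j = 1000^j$. Add to the library the smooth functions
\begin{equation*}
\Phi_1(x,z,s) = \sum_j d_j^{-4} W_j(x,z) e^{\mathrm i N_j s}, \qquad \Phi_2(s) = \sum_j d_j e^{\mathrm i N_j s}.
\end{equation*}
Take a bump function of integral one and width $2^{-j}/100$. Convolve it with the uniform probability densities on intervals of length $2\pi / \abs{N_l - N_j}$, for all $l \neq j$. These lengths add up to at most $4 \pi j / N_j \leq 2^{-j}/30$. After a translation we obtain a function $\varrho_j$, supported in the first half of the loading interval, with
\begin{equation*}
\nrm{\varrho_j}_{C^m} \leq C_m 2^{j(m+1)}, \qquad \int \varrho_j \, \ud t = 1, \qquad \int \varrho_j(t) e^{\mathrm i (N_l - N_j) t} \, \ud t = 0 \quad (l \neq j).
\end{equation*}
Use $b = d_j e^{-\mathrm i N_j t} \varrho_j$ as a complex signal, and let $\dot B_k = b \, \Phi_k(X,s+t)$ for $k = 1,2$. The map $X$ does not change during loading. Halfway through the loading interval we therefore have
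\begin{equation*}
B_1 = d_j^{-3} W_j(X) e^{\mathrm i N_j s}, \qquad B_2 = d_j^2 e^{\mathrm i N_j s}, \qquad \operatorname{Re} (B_1 \overline{B_2}) = d_j^{-1} W_j(X).
\end{equation*}
In the second half, let $\dot Y = \tilde b \operatorname{Re} (B_1 \overline{B_2})$, where $\tilde b$ is a bump of integral $d_j$ and width comparable to $2^{-j}$.

During unloading we repeat these two operations in the reverse order and with the opposite signs, using a translate of $\varrho_j$. By hypothesis $W_j(X)$ has the same value as during loading, so all three registers return to zero.
\end{proof}

\subsection{The registers}
By \eqref{eq:negl}, \eqref{eq:bounds} and Lemma \ref{lem:library}, we may load the following into registers in every slot:
\begin{equation*}
\dlt \alpha, \quad D, \quad \beta = h^{-1/2}, \quad \Theta = \dlt \theta, \quad S = \dlt_* \alpha J \theta, \quad S_0 = \dlt_* \alpha J_0 \theta, \quad S_1 = \dlt \alpha J_0 \theta.
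\end{equation*}
We call these the \emph{loaded} registers. Only $S$ contains the high-frequency function $w$.

Let $\calP$ be the class of polynomials in the loaded registers and in $\kappa$, $\kappa^{-1}$, $(1+\kappa)^{-1}$ whose coefficients are negligible signals supported in the middle halves of the runs. The identity
\begin{equation*}
\dot \kappa = - \frac{c \dot c}{\dlt^2} (\dlt \alpha)^2 \kappa^{-1}
\end{equation*}
shows that $\kappa$, $\kappa^{-1}$ and $(1+\kappa)^{-1}$ have time derivatives in $\calP$. Since the loaded registers are constant during the runs, $\calP$ is closed under time differentiation. We may therefore include these three functions, and any finite number of elements of $\calP$, among the registers. We include
\begin{equation*}
F = \dlt^{-1} \big( \ddot \kappa + \omega (\kappa - 1) \big), \qquad \eta = h^{1/2} \xi_0, \qquad v = \dot \eta.
\end{equation*}
They belong to $\calP$ by \eqref{eq:negl}, \eqref{eq:bounds} and the formulas
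\begin{equation*}
\kappa - 1 = - \frac{c^2}{\dlt^2} (\dlt \alpha)^2 (1+\kappa)^{-1}, \qquad \xi_0 = \dlt^{-1} \big( (\kappa - 1) \Theta + c S_1 \big).
\end{equation*}

The coefficient of $D \cdot \xi$ in \eqref{eq:write} is negligible. Using a separate signal for each possible target, we see that $Z$, $\rho^0$ and $\rho^1$ obey equations of the required form.

We need four more signals. Each is zero except as specified:
\begin{equation*}
\gamma^k = \frac{\omega}{h} \ \hbox{ in the stages } n \equiv k \ (2), \qquad
e_1 = \frac{\ddot c + \omega c}{\dlt_*} \ \hbox{ on } I_j^+, \qquad
e_2 = \frac{\ddot c + \omega c}{\dlt} \ \hbox{ on } I_j^-,
\end{equation*}
where $k = 0,1$. They are negligible by \eqref{eq:negl} and \eqref{eq:bounds}; for $e_1$ we use \eqref{eq:seed}. We call the runs on which one of these signals has been specified its \emph{active} runs. By \eqref{eq:xi},
\begin{equation} \label{eq:forces}
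\ddot \xi + \omega \xi = F \Theta + e_1 S + e_2 S_1, \qquad \ddot \xi_0 + \omega \xi_0 = F \Theta + e_1 S_0 + e_2 S_1.
\end{equation}

\subsection{The Lagrangian}
We first consider
\begin{equation} \label{eq:Lambda0}
\begin{aligned}
\Lambda_0 = {} & \sum_{k=0,1} \gamma^k \big( \rho^k \cdot \xi + \tfrac12 \abs{\eta}^2 \big) + (F \Theta + e_2 S_1) \cdot (\xi - \beta \eta) \\
& + e_1 (S \cdot \xi - \beta S_0 \cdot \eta) + \beta^2 \big( \tfrac12 \abs{v}^2 - v \cdot \dot \eta \big).
\end{aligned}
\end{equation}
The terms containing $\xi$ exert the required force. The remaining terms are the negative of a Lagrangian for the model displacement $\xi_0 = \beta \eta$. Call $\rho^0, \rho^1, \beta, \Theta, S, S_0, S_1$ the \emph{parameters} of $\Lambda_0$. For a parameter $Y$, let $R_Y = \rd_Y \Lambda_0$ along the trajectory.

\begin{lemma} \label{lem:reaction}
The following statements hold along every trajectory.
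\begin{enumerate}
\item $\ddot \xi + \nb P(t,x+\xi) = \rd_\xi \Lambda_0$.
\item The Euler-Lagrange equations of $\Lambda_0$ for $F$, $\eta$ and $v$ are satisfied.
\item The derivative of $\Lambda_0$ with respect to each of $\gamma^0, \gamma^1, e_1, e_2$ vanishes during the active runs of that signal.
\item For each parameter $Y$, the reaction $R_Y$ is an affine function of $\xi$ with coefficients in $\calP$, and $\int_{I_j} R_Y \, \ud t = 0$ for every $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside the runs, $\xi$, $F$, $\eta$, $v$ and the four signals all vanish, and so does every first derivative of $\Lambda_0$. Consider then a run in stage $n$. There $\gamma^n = \omega \beta^2$, $\gamma^{n+1} = 0$ and $\rho^n = \nb P_n(x)$.

(1) By \eqref{eq:sphere}, $\nb P(t,x+\xi) = \gamma^n \rho^n + \omega \xi$. Now use the first identity in \eqref{eq:forces}.

(2) The equation for $v$ is $v = \dot \eta$. The equation for $F$ is $\Theta \cdot (\xi - \xi_0) = 0$, which holds because $J$ and $J_0$ are skew. The equation for $\eta$ is
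\begin{equation*}
- \beta^2 \dot v = \gamma^n \eta - \beta (F \Theta + e_1 S_0 + e_2 S_1),
\end{equation*}
which is $\beta$ times the second identity in \eqref{eq:forces}.

(3) The derivative in $\gamma^n$ is $\nb P_n(x) \cdot \xi + \frac{h}{2} \abs{\xi_0}^2$, which is zero by \eqref{eq:sphere}. On $I_j^+$ we have $S \cdot \xi = \dlt_* c \alpha^2 \abs{\theta}^2 = S_0 \cdot \xi_0$. On $I_j^-$ we have $\xi = \xi_0$.

(4) The first claim can be read off from \eqref{eq:Lambda0}. For the second, recall that on each run $\kappa$, $\omega$ and $F$ are even about the midpoint, while $c$ and $e_1$ are odd. Recall also that passing from $I_j^+$ to $I_j^-$ preserves $c$ and $\kappa$ and changes the sign of $\omega$. We treat the parameters in turn.
\begin{itemize}
\item We have $R_{\rho^{n+1}} = 0$ and $R_{\rho^n} = h^{-1} \omega \xi$. The integral of $\omega c$ vanishes on each run, and the integrals of $\omega (\kappa - 1)$ over the two runs cancel.
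\item We have $R_\Theta = F (\xi - \xi_0)$. This is odd on $I_j^+$ and zero on $I_j^-$.
\item We have $R_{S_1} = e_2 (\xi - \xi_0) = 0$.
\item We have $R_S = e_1 \xi$ and $R_{S_0} = - e_1 \xi_0$. Here $\int e_1 (\kappa - 1) \, \ud t = 0$ by parity, and $\int e_1 c \, \ud t = 0$ by \eqref{eq:seed}.
\item By \eqref{eq:forces}, $R_\beta = - \beta^{-1} \big( (\ddot \xi_0 + \omega \xi_0) \cdot \xi_0 + \abs{\dot \xi_0}^2 \big)$. Its integral is $- \beta^{-1} \int \omega \abs{\xi_0}^2 \, \ud t$, and by \eqref{eq:sphere} the two runs cancel. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:program}]
Two modifications of $\Lambda_0$ are needed.

First, we write each of $\gamma^0, \gamma^1, e_1, e_2$ as a product $b' b''$ of two signals supported in its active runs. We take for $b'$ a cutoff at scale $2^{-j}$, equal to $d_j$ on the middle half of each active run, and for $b''$ the original signal divided by $d_j$. From now on $b'$ and $b''$ are the variables in $\Lambda_0$. By Lemma \ref{lem:reaction}(3), we have $\rd_{b'} \Lambda_0 = \rd_{b''} \Lambda_0 = 0$ at all times.

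Second, we absorb the reactions $R_Y$. For each parameter $Y$, let $\tau_Y$ be a signal that equals $d_j$ on $I_j^+ \cup I_j^-$ and is supported in the middle four parts of $I_j$. For $Y = \rho^k$ we do this only in the stages $n \equiv k \pmod 2$, and set $\tau_Y = 0$ in the others. Then $Y$ is constant on each component of the support of $\tau_Y$. Introduce a register $\mu_Y$ by
\begin{equation*}
\mu_Y(0) = 0, \qquad \dot \mu_Y = d_j^{-1} R_Y \quad \hbox{on } I_j.
\end{equation*}
By Lemma \ref{lem:reaction}(4), this equation has the required form, and $\mu_Y$ vanishes except on the intervals $I_j^+ \cup I_j^-$ on which $\tau_Y = d_j$. Set
\begin{equation*}
\Lambda = \Lambda_0 + \sum_Y \tau_Y \, \mu_Y \cdot \dot Y.
\end{equation*}
The Euler-Lagrange equation for $Y$ is now $\frac{\ud}{\ud t} (\tau_Y \mu_Y) = R_Y$, and it holds by construction. The equation for $\mu_Y$ is $\tau_Y \dot Y = 0$, and $\rd_{\tau_Y} \Lambda = \mu_Y \cdot \dot Y = 0$. No other register or signal appears in $\Lambda$. Together with Lemma \ref{lem:reaction}(1) and (2), this proves \eqref{eq:EL} for $t<1$.

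As $t \to 1$, the registers $\rho^0$ and $\rho^1$ converge uniformly to functions of $x$. The registers $\kappa$, $\kappa^{-1}$, $(1+\kappa)^{-1}$ converge uniformly to constants. All the other registers, as well as $\xi$ and $\dot \xi$, converge uniformly to zero. We keep the registers at their limits for $t \geq 1$. All first derivatives of $\Lambda$ then vanish, so \eqref{eq:EL} continues to hold. Finally, $P = \gamma^n P_n$ is bounded in $C^1(\bbT^6)$, and the lists of signals and registers do not depend on $n_0$.
\end{proof}

\section{Proof of the main theorem} \label{sec:mixing}
Let $f_0(z) = \cos (\lmb_2 z_1)$, and let $f(t) = f_0 \circ X(t)^{-1}$ on $\bbT^8$ for $t<1$. Then $\nrm{f(t)}_{L^2}^2 = \frac12$. For a continuous function $\varphi$ we have $\int f(t) \varphi = \int f_0 \, \varphi(X(t))$, and $X(t)$ converges uniformly. Hence $f(t)$ has a weak limit $f_*$ as $t \to 1$. Likewise $f(t)^2$ has a weak limit $\overline{f^2}$, and $\overline{f^2} \geq f_*^2$ by convexity.

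\begin{proposition}[Mixing] \label{prop:mixing}
We have $\nrm{f_*}_{L^2(\bbT^8)}^2 \leq C 2^{-n_0}$.
\end{proposition}
\begin{proof}
Fix $x \in \mathcal C$, and let $f_n(z)$ be the value of $f$ at $(x,z)$ at the end of stage $n$. Let $\mathbf e_n$ be the unit vector in the direction of $z_n$. By \eqref{eq:stage},
\begin{equation*}
f_n(z) = f_{n-1} \big( z - \lmb_{n+1}^{-1/2} \sin (\lmb_{n+2} z_{n+1}) \, \mathbf e_n \big).
\end{equation*}
By induction, the Lipschitz constant of $f_n$ is at most $\lmb_{n+2}^2$.

Let $\mathcal A_n$ be the operator that averages over the interval $[z_{n+1}, z_{n+1} + 2\pi / \lmb_{n+2}]$ in the variable $z_{n+1}$. Note that $\mathcal A_0 f_0 = 0$. Let
\begin{equation*}
\mathcal B_n \varphi(z) = \int_\bbT \varphi \big( z - \lmb_{n+1}^{-1/2} \sin \tau \, \mathbf e_n \big) \, \ud \tau.
\end{equation*}
The Lipschitz bound for $f_{n-1}$ gives $\abs{\mathcal A_n f_n - \mathcal B_n f_{n-1}} \leq 2 \pi \lmb_{n+1}^2 / \lmb_{n+2}$.

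Both $\mathcal B_n$ and $\mathcal A_{n-1}$ are Fourier multipliers in the variable $z_n$. At frequency $k$, the symbol of $\mathcal B_n$ is a Bessel function, bounded by $1$ and by $C (\lmb_{n+1}^{-1/2} \abs{k})^{-1/2}$. The symbol of $1 - \mathcal A_{n-1}$ is bounded by $C \min \{ 1, \abs{k} / \lmb_{n+1} \}$. Hence $\mathcal B_n (1 - \mathcal A_{n-1})$ has norm at most $C \lmb_{n+1}^{-1/4}$ on $L^2(\bbT^2)$, and
\begin{equation*}
\nrm{\mathcal A_n f_n}_{L^2} \leq \nrm{\mathcal A_{n-1} f_{n-1}}_{L^2} + C \lmb_{n+1}^{-1/4}.
\end{equation*}
Summing, we obtain $\nrm{\mathcal A_n f_n}_{L^2} \leq C \lmb_2^{-1/4}$ for all $n$, uniformly in $x \in \mathcal C$.

On the other hand, $(1 - \mathcal A_n) f_n \rightharpoonup 0$, because the length of the averaging interval tends to zero. It follows that $\nrm{f_*}_{L^2(\mathcal C \times \bbT^2)} \leq C \lmb_2^{-1/4}$. Outside $\mathcal C \times \bbT^2$ we use $\abs{f_*} \leq 1$ and \eqref{eq:cantor}.
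\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0$ so large that $\nrm{f_*}_{L^2}^2 \leq \eps/4$. Let $M'$, its metric, and $u'$ be given by Theorem \ref{thm:abstract} and Proposition \ref{prop:program}, and let $p$ be the pressure of $u'$. The dimension of $M'$ does not depend on $n_0$. Set $f(t) = f_*$ for $t \geq 1$, and regard $f$ as a function on $M'$.

For $t<1$, the functions $f$ and $f^2$ are transported by $u'$. For $t \geq 1$, they are constant in time and depend only on the $\bbT^8$ coordinates, while $u'$ is divergence-free and has no component in these directions. Moreover, $f$ is weakly continuous at $t=1$. In the sense of distributions on $(0,2) \times M'$ we therefore have
\begin{equation} \label{eq:scalar}
\rd_t f + \dv (f u') = 0, \qquad \rd_t f^2 + \dv (f^2 u') = - \dlt_{t=1} \otimes \big( \overline{f^2} - f_*^2 \big) \leq 0.
\end{equation}

Let $M = M' \times \bbT$ with the product metric, and let $\rd_*$ be the unit vector field along the new circle. For a constant $L$, put $u = u' + L f \, \rd_*$. Since nothing depends on the new coordinate, the first identity in \eqref{eq:scalar} shows that $(u,p)$ is a bounded weak solution of \eqref{eq:euler}. It is smooth for $t<1$. The second identity, added to the local energy equality for $u'$, gives the local energy inequality for $u$.

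If $\calE'$ denotes the constant energy of $u'$, then
\begin{equation*}
\calE(t) = \calE' + \tfrac14 L^2 \quad (t<1), \qquad \calE(t) = \calE' + \tfrac12 L^2 \nrm{f_*}_{L^2}^2 \leq \calE' + \tfrac18 \eps L^2 \quad (t \geq 1).
\end{equation*}
Taking $L$ large completes the proof.
\end{proof}

\appendix
\section{Weak-strong uniqueness up to the singular time} \label{sec:ws}
Here we prove Corollary \ref{cor:forced} by the standard relative energy argument (see, e.g., \cite{BDS}).

Let $t<1$, and take $\varphi = u$ in \eqref{eq:weak} for $u^\nu$. We use admissibility, the equation for $u$, and the identity $\langle u, \nb_{u^\nu - u} u \rangle = 0$. This gives
\begin{align*}
\tfrac12 \nrm{u^\nu(t) - u(t)}_{L^2}^2 &\leq \nrm{u(0)}_{L^2}^2 - \langle u^\nu(t), u(t) \rangle \\
&= - \int_0^t \Big( \langle u^\nu - u, \nb_{u^\nu - u} u \rangle + \nu \langle u^\nu, \Hlap u \rangle \Big) \, \ud t'.
\end{align*}
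By Gronwall's inequality, $\nrm{u^\nu(t) - u(t)}_{L^2}^2 \leq C(t) \, \nu$, where $C(t)$ depends only on the smooth solution $u$ on $[0,t]$.

For a fixed smooth divergence-free $\varphi$, the functions $t \mapsto \langle u^\nu(t), \varphi \rangle$ are Lipschitz on $[0,1]$, uniformly in $0 \leq \nu \leq 1$, by \eqref{eq:weak} and admissibility. Letting $t \to 1$, we conclude that $u^0(1) = u(1)$ and that $u^\nu(1) \rightharpoonup u(1)$ as $\nu \to 0$.

A weak solution with constant energy would be admissible. It would therefore coincide with $u$ on $[0,1]$, which is impossible when $\calE(1) < \calE(0)$. The last assertion of the corollary follows because $e^{s \Hlap}$ is a compact contraction on $L^2(M)$. \qed

\end{document}
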